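# Smooth images of projective homogeneous varieties in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A projective homogeneous variety with Picard group $\mathbf Z$ is known to be a flag variety or, in characteristic two, an exotic fivefold of type $G_2$. We show that the same list contains every smooth projective variety with Picard group $\mathbf Z$ which is a separable image of this fivefold, or of a flag variety of any Picard rank. For an arbitrary parabolic subgroup scheme $P$, we then split every finite separable morphism from $G/P$ onto a smooth variety into an isomorphism and factors whose targets have Picard rank one. In particular, smooth separable images of flag varieties are flag varieties in every characteristic. An example shows that this fails for inseparable images.

**Contents.** Introduction. 1. Preliminary work on contractions and rational curves. 2. Targets of Picard rank one. 3. Higher Picard ranks and inseparable morphisms.

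## Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p\ge 0$. A *parabolic variety* is a projective quotient $G/P$ of a semisimple group by a subgroup scheme. It is a *flag variety* if $P$ can be taken reduced.

Parabolic subgroup schemes were classified by Wenzel [Wen] and by Haboush and Lauritzen [HL] when $p\geq5$ or $G$ is simply laced. Maccan [Mac1, Theorem 1] proved, for all $p$, that a homogeneous projective variety with Picard group $\mathbf Z$ is either a flag variety or a fivefold $G_2/P_{\mathfrak l}$ which exists only for $p=2$. She then treated all Picard ranks [Mac2] and computed the connected automorphism groups [Mac3]. Brion, Maccan and Srimathy [BMS] studied these varieties over arbitrary fields.

All these results start from a transitive action. One may ask whether it suffices that the variety be smooth and be the image of a homogeneous one, under a morphism which respects no group action. Over $\mathbf C$, Lazarsfeld [Laz] showed that smooth images of projective spaces are projective spaces. Images of quadrics were treated in [PS] and [CS], the latter also in positive characteristic. Hwang and Mok [HM1] proved that a finite morphism from a complex flag variety of Picard rank one onto a projective manifold is an isomorphism, unless the target is a projective space. Lau [Lau] extended this to all flag varieties of complex simple groups.

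At the end of [Mac1, Section 2], Maccan notes that the inseparable morphism $G_2/P^{\alpha_1}\to G_2/P_{\mathfrak l}$ is a counterexample in positive characteristic, and proposes to consider generically étale morphisms. Our first result settles this question and extends her classification.

**Theorem 1.** *Let $X$ be a flag variety of any Picard rank, or a homogeneous projective variety with Picard group $\mathbf Z$. Let $f\colon X\to Y$ be a separable surjective morphism onto a smooth projective variety with Picard group $\mathbf Z$. Then $Y$ is a flag variety, or $p=2$ and $Y\simeq G_2/P_{\mathfrak l}$. More precisely, either $Y$ is a projective space or $f_*\mathcal O_X=\mathcal O_Y$.*

The case $f=\mathrm{id}$ gives back Maccan's theorem, which we use in the proof. The second result allows arbitrary stabilizers, and arbitrary Picard ranks on both sides.

**Theorem 2.** *Let $X=G/P$ be a parabolic variety and $f\colon X\to Y$ a finite separable morphism onto a smooth projective variety. Then $f$ is isomorphic to a product*
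$$\mathrm{id}\times f_1\times\dots\times f_s\colon\ X_0\times X_1\times\dots\times X_s\longrightarrow X_0\times Y_1\times\dots\times Y_s,$$
*where the $X_i$ are parabolic varieties, the $Y_i$ have Picard rank one, and $\deg f_i>1$. If $X_i$ is a flag variety or has Picard rank one, then $Y_i$ is a projective space.*

*In particular, $Y$ is homogeneous in each of the following cases:*

1. *$X$ is a flag variety, and then so is $Y$;*
2. *$X$ and $Y$ have the same Picard rank;*
3. *$G$ is simple and $Y$ has Picard rank at least two, and then $f$ is an isomorphism.*

Projective spaces cannot be avoided, since every $X_i$ has finite separable projections onto one.

Section 1 collects the tools: a criterion for a contraction of $X$ to descend to $Y$, and a characterization of projective space.

Section 2 proves Theorem 1. As in [HM1], we lift minimal rational curves from $Y$ to $X$ and compare them with the kernel of $df$ along the ramification divisor. Generic smoothness is not available, and we use the $G$-orbits in $X\times X$ instead. The variety $G_2/P_{\mathfrak l}$ needs a separate argument, because its tangent bundle is not nef.

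Section 3 proves Theorem 2. The splitting is obtained by a set-theoretic argument, so it also gives information without separability.

**Proposition 3.** *Let $G$ be simple. Every finite morphism from a parabolic variety $G/P$ onto a smooth projective variety of Picard rank at least two is purely inseparable.*

For every $p>0$, Example 3.2 shows that such a target need not be homogeneous. Two cases with target of Picard rank one remain open: inseparable morphisms, and sources of higher Picard rank which are not flag varieties. They are stated as a problem at the end.

## 1. Preliminary work on contractions and rational curves

### 1.1. Setting and notation

Varieties are integral. A *contraction* is a morphism $\pi$ of projective varieties with $\pi_*\mathcal O=\mathcal O$. We write $\mathbf P(V)$ for the space of lines in $V$.

Let $G\supset B\supset T$ be a simply connected semisimple group, a Borel subgroup and a maximal torus. The roots of $B$ are positive, and $\Delta$ is the set of simple roots. Root subgroups and root spaces are denoted by $U_\gamma$ and $\mathfrak g_\gamma\subset\mathfrak g=\operatorname{Lie}G$. Let $X=G/P$ with $P\supset B$, with base point $o$ and dimension $n$. Let $I\subset\Delta$ be the set of simple roots of the Levi subgroup of $P_{\rm red}$. The Lie algebra of the stabilizer of $x\in X$ is denoted by $\mathfrak g_x$.

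We use the following facts; for the first two, see [Mac1, Section 3.2].

**(X1)** The cone of curves of $X$ is simplicial, generated by rational curves $C_\alpha$ with $\alpha\in\Delta\setminus I$. Effective divisors are nef, and nef line bundles are globally generated.

**(X2)** The contractions $\pi_Q\colon X\to X_Q$ are indexed by the reduced parabolic subgroups $Q\supset P_{\rm red}$. They are equivariant and flat, and the reduced fibre through $x=go$ is $F_Q(x)=gQo$. The curve $C_\alpha$ is contracted if and only if $U_{-\alpha}\subset Q$. If $P$ is reduced, then $X_Q=G/Q$.

**(X3)** If $Q\cap Q^*=P_{\rm red}$ and $Q^*Q=G$, then $X\simeq X_Q\times X_{Q^*}$.

For (X3), a dimension count shows that every root is a root of $Q$ or of $Q^*$. Applied to the lowest roots, this shows that each simple factor of $G$ lies in $Q$ or in $Q^*$. We conclude because $P$ is the product of its intersections with the simple factors [Mac2, Lemma 1.2].

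**Lemma 1.1.** *Let $Y$ be smooth and let $f\colon X\to Y$ be finite and surjective. If $Y'$ is a normal variety and $Y'\to Y$ is finite, surjective and étale in codimension one, then $Y'\simeq Y$.*

*Proof.* By purity of the branch locus, $Y'\to Y$ is étale. We may assume $P$ reduced. Since $X$ is simply connected, $f$ lifts to a surjection $X\to Y'$.

If $Y'\to Y$ has degree greater than one, then $Y'\times_YY'$ has a component disjoint from the diagonal. Its preimage in $X\times X$ contains an $n$-dimensional subvariety $W$ which dominates the first factor and misses the diagonal. The class of the diagonal is a sum of products of Schubert classes, one of which is $[\{o\}\times X]$. Effective cycles on $X\times X$ have nonnegative intersection numbers, so $W$ has positive intersection with the diagonal. This is a contradiction. ∎

### 1.2. Descending contractions

We start with two observations.

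**(A)** A finite surjection $h$ from a variety onto a normal variety is universally open [EGA, IV, 14.4.4]. Hence, after base change to an irreducible variety, every irreducible component of the source dominates the base.

**(B)** For any morphism $f$ from $X$ to a projective variety, the condition $f(F_Q(x))=f(F_{Q'}(x'))$ is closed on $X\times X$.

Indeed, the triples $(x,u,x')$ with $u\in F_Q(x)$ and $f(u)\notin f(F_{Q'}(x'))$ form an open subset of $(X\times_{X_Q}X)\times X$. By flatness, its image in $X\times X$ is open. So each of the two inclusions is a closed condition.

**Lemma 1.2.** *Let $h\colon X\to Y$ be a finite surjection onto a normal projective variety. The following are equivalent.*

*(a) There are a contraction $\phi_Q\colon Y\to Y_Q$ and a finite morphism $h_Q\colon X_Q\to Y_Q$ with $\phi_Qh=h_Q\pi_Q$.*

*(b) The subvariety $h(F_Q(x))$ depends only on $h(x)$.*

*(c) There is a map of sets $\psi$ on a dense open subset $Y^0\subset Y$ such that every fibre of $\psi h$ is the intersection of $h^{-1}(Y^0)$ with a finite union of fibres of $\pi_Q$.*

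When these conditions hold, we say that $Q$ *descends along* $h$.

*Proof.* For (a)⇒(c), take $\psi=\phi_Q$.

Assume (c), and let $h(x)=h(x')\in Y^0$. Let $F$ be an irreducible component of $h^{-1}h(F_Q(x'))$ through $x$. By (A), it maps onto $h(F_Q(x'))$. Thus $F$ has the dimension of a fibre of $\pi_Q$, and $\psi h$ is constant on a dense open subset of $F$. Hence $F=F_Q(x)$, so $h(F_Q(x))=h(F_Q(x'))$. By (A) and (B), this equality extends to all of $X\times_YX$. This proves (b).

Assume (b). Let $\mathcal A$ be very ample on $X_Q$, and let $\mathcal L$ be the norm of $\pi_Q^*\mathcal A$ along $h$ [EGA, II, 6.5]. Each $D\in|\mathcal A|$ gives a section of $\mathcal L$ vanishing exactly on $h(\pi_Q^{-1}D)$, so $\mathcal L$ is globally generated. By (b), the set $h^{-1}h(\pi_Q^{-1}D)$ is a union of fibres of $\pi_Q$, and it contains $\pi_Q^{-1}D$. By (X1), $h^*\mathcal L$ therefore has degree zero exactly on the curves contracted by $\pi_Q$. The contraction defined by $\mathcal L$ satisfies (a). ∎

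**Lemma 1.3.** *Keep the notation of Lemma 1.2.*

*(i) If $Q$ and $Q'$ descend, so does the subgroup they generate.*

*(ii) The cone of curves of $Y$ is generated by the classes $h_*C_\alpha$. For each extremal ray, the subgroup $Q$ generated by $P_{\rm red}$ and the $U_{-\alpha}$ with $h_*C_\alpha$ in this ray descends.*

*(iii) If $h$ is separable and $Q$ descends, then $h_Q$ is separable.*

*Proof.* (i) The fibres for the generated subgroup are obtained by forming chains of fibres of $\pi_Q$ and $\pi_{Q'}$. So condition (b) is preserved.

(ii) The first assertion follows from (X1). Choose a nef line bundle $\mathcal L$ on $Y$ vanishing exactly on the ray. Then $h^*\mathcal L$ is globally generated, hence so is its norm $\mathcal L^{\deg h}$. This gives (a).

(iii) The field $k(Y_Q)$ is algebraically closed in $k(Y)$. So an element of $k(X_Q)$ has the same minimal polynomial over these two fields. ∎

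### 1.3. Minimal rational curves

Let $f\colon X\to Y$ be finite, separable and surjective, with $Y$ a smooth Fano variety. We use the theory of [Kol, Chapter II].

Let $d$ be the least anticanonical degree of a family of rational curves dominating $Y$. Choose a dense open subset $Y^\circ$ over which $f$ is étale and which meets no rational curve of smaller degree. We regard a rational curve as a morphism $C=\mathbf P^1\to Y$, birational onto its image. It is *free* if $T_Y|_C$ is globally generated, and *very free* if $T_Y|_C$ is ample.

We assume that
$$H^1(C,T_Y|_C)=0\quad\text{for every rational curve of degree $d$ meeting }Y^\circ.\tag{1}$$
This will be checked in both cases where it is needed. These curves then form a smooth parameter space of dimension $n+d-3$. Fix a component $\mathcal M$ whose members dominate $Y$. Let $\mathcal U\to\mathcal M$ be the universal $\mathbf P^1$-bundle, and set $\mathcal V=\mathcal U\times_{\mathcal M}\mathcal U$.

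By minimality of $d$, the fibre of $\mathcal U\to Y$ over $y\in Y^\circ$ is projective. We denote by $\mathcal M_y$ the normalization of one of its irreducible components; it has dimension $d-2$ for general $y$. The induced $\mathbf P^1$-bundle $\mathcal U_y\to\mathcal M_y$ has a section $\sigma$ contracted to $y$.

Bend-and-break says that $\mathcal U_y\to Y$ *contracts no curve outside* $\sigma$. Otherwise, a ruled surface with two-dimensional image would have two distinct contracted sections. They would be numerically equal and of negative square, which is impossible. Consequently,
$$\mathcal V\to Y\times Y\text{ has finite fibres over pairs of distinct points, one of which is in }Y^\circ.\tag{2}$$

Suppose that all members of $\mathcal M$ are free. Then $\mathcal U\to Y$ is smooth, so $\mathcal U\times_YX$ is smooth over $X$. Let $\mathcal U_j$ be its connected components.

The curves $C\times_YX$ are finite flat and generically étale over $C$, hence reduced. So in the Stein factorization $\mathcal U_j\to\mathcal M_j\to\mathcal M$, the second map is étale. The generic fibre of the first map is regular, geometrically reduced and geometrically connected, hence geometrically integral. Thus a general member $C'$ of $\mathcal M_j$ is an *integral connected component* of some $C\times_YX$. It maps birationally onto its image in $X$, and it may be singular.

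The next result is the characterization of Cho, Miyaoka and Shepherd-Barron [CMS] in our setting. The argument is theirs and Mori's [Mor], in the form given by Kebekus [Keb]. We adapt it to all characteristics.

**Proposition 1.4.** *If the general member of $\mathcal M$ is very free, then $Y\simeq\mathbf P^n$.*

*Proof.* We may assume $n\geq2$. The map $\mathcal V\to Y\times Y$ is dominant, so $d=n+1$ by (2). A very free member therefore has $T_Y|_C\simeq\mathcal O(2)\oplus\mathcal O(1)^{n-1}$. It is immersed, with normal bundle $N_C\simeq\mathcal O(1)^{n-1}$. Since $H^0(N_C(-2))=0$, the tangent map $\mathcal U\dashrightarrow\mathbf P(T_Y)$ is étale along such a member. For the same reason, $\mathcal V\to Y\times Y$ is étale at its pairs of distinct points.

**Step 1.** For general $(y,z)\in Y\times Y$, the finitely many members through $y$ and $z$ are very free and smooth at both points. They also have distinct tangent directions at $z$. Indeed, pairs of distinct very free members tangent at a marked point form a family of dimension at most $2n-1$, and each pair meets in finitely many points.

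**Step 2.** Fix a general $y$, and let $\mathcal U_y\to\overline{\mathcal U}\xrightarrow{g}Y$ be the Stein factorization. The first map contracts $\sigma$ to a point $v$ and is an isomorphism elsewhere. We claim that $g$ is étale at $v$.

If not, then by normality the henselization of $g$ at $v$ has degree at least two. Let $C\in\mathcal M_y$ be general, with marked point $c$. The map $\overline{\mathcal U}\times_YC\to C$ is generically étale. So its source has a component through $(v,c)$ which dominates $C$ and differs from the tautological section. Let $\Gamma$ be the normalization of this component, and let $m$ be its degree over $C$.

The lift $\Gamma\to\mathcal U_y$ gives a ruled surface $S\to\Gamma$ with two distinct sections $\sigma$ and $s$ which meet. The degrees of $-K_Y$ on $\sigma$, on $s$ and on a fibre are $0$, $md$ and $d$. Hence $s$ is numerically equivalent to $\sigma$ plus $m$ fibres, and
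$$\deg T_{S/\Gamma}|_s=s^2=s\cdot\sigma+m>m.$$
Since $N_C|_\Gamma$ is a sum of line bundles of degree $m$, the natural map $T_{S/\Gamma}|_s\to N_C|_\Gamma$ vanishes. Thus a second member through $y$ is tangent to $C$ at a general point of $C$. This contradicts Step 1.

**Step 3.** By purity, the non-étale locus of $g$ is a divisor. It misses $v$ and all very free members. Its preimage in $\mathcal U_y$ is therefore a union of fibres which misses $\sigma$, so it is empty. By Lemma 1.1, $g$ is an isomorphism.

Hence $\mathcal M_y$ is smooth, and for every member $C$ the deformations fixing the marked point generically generate $T_Y|_C$. So all members of $\mathcal M_y$ are very free. The tangent map $\mathcal M_y\to\mathbf P(T_yY)$ is then étale, hence an isomorphism. It identifies the normal bundle of $\sigma$ with $\mathcal O(-1)$. Since $H^1(\mathbf P^{n-1},\mathcal O(1))=0$, the bundle $\mathcal U_y$ is the blow-up of $\mathbf P^n$ at a point, with exceptional divisor $\sigma$. Thus $Y\simeq\overline{\mathcal U}\simeq\mathbf P^n$. ∎

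## 2. Targets of Picard rank one

**Theorem 2.1.** *Let $X$ be a flag variety or the variety $G_2/P_{\mathfrak l}$. Let $f\colon X\to Y$ be a finite separable morphism onto a smooth projective variety of Picard rank one. Then $f$ is an isomorphism or $Y\simeq\mathbf P^n$.*

This implies Theorem 1. Indeed, by [Mac1, Theorem 1], the source in Theorem 1 is one of these varieties. So is the middle term of the Stein factorization, by (X2), and the finite part of that factorization is separable.

For the rest of the section, assume that $f$ is not an isomorphism. By Lemma 1.1, its ramification divisor $R$ is nonzero. In both cases $X$ is Fano (see Subsection 2.2 for the second). Since $-f^*K_Y=-K_X+R$, the variety $Y$ is Fano too.

### 2.1. Flag varieties

Let $P$ be reduced, so that $\mathfrak g$ generates $T_X$. If a rational curve $C$ meets $Y^\circ$, then the pull-back of $T_Y$ to any component of $C\times_YX$ is generically generated by $\mathfrak g$. Hence $C$ is free. So (1) holds and the families $\mathcal M_j$ are defined.

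There are finitely many $G$-orbits in $X\times X$. The stabilizer of a pair is smooth, since its Lie algebra is spanned by those of a maximal torus and of the root subgroups it contains. Thus $\mathfrak g$ spans the tangent spaces of each orbit $O$. For $(x_1,x_2)\in O$, it follows that
$$\mathfrak a(x_1,x_2):=\mathfrak g_{x_1}+\mathfrak g_{x_2}$$
has codimension $\operatorname{codim}O$ in $\mathfrak g$.

The scheme $\mathcal V_j=\mathcal U_j\times_{\mathcal M_j}\mathcal U_j$ is irreducible of dimension $n+d-1$. By (2), it is generically finite over its image in $X\times X$. For general $C\in\mathcal M$, write $T_Y|_C=E\oplus\mathcal O^b$ with $E$ ample.

**Lemma 2.2.** *The closure of the image of $\mathcal V_j$ is the closure of a $G$-orbit $O_j$ of codimension $b$. For general $C'\in\mathcal M_j$, the space $\mathfrak a(x_1,x_2)$ is the same for all pairs of points of $C'$ which map into $O_j$.*

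*Proof.* Let $C'$ lie over $C$. Applying $df$ and projecting to $\mathcal O^b$ gives a surjection
$$\lambda\colon\mathfrak g\longrightarrow H^0(C',\mathcal O^b)=k^b.$$
Its kernel contains $\mathfrak g_x$ for every $x$ in the image of $C'$.

Let $\Lambda_j$ be the closure of the image of $\mathcal V_j$, and let $O_j$ be the orbit containing its generic point. Take a general point $(C',x_1,x_2)$ of $\mathcal V_j$, and identify $T_{x_i}X$ with $T_{f(x_i)}Y$. The differential of $\mathcal V_j\to X\times X$ has the same image as the evaluation of $H^0(C,T_Y|_C)$ at the two points. This image $L$ consists of the pairs of vectors having the same component in $k^b$. It has codimension $b$, and it contains the image of $\mathfrak g$. Therefore
$$T_{(x_1,x_2)}O_j\subset L\subset T_{(x_1,x_2)}\Lambda_j\subset T_{(x_1,x_2)}O_j.$$
This proves the first assertion. For the second, $\mathfrak a(x_1,x_2)$ is contained in $\ker\lambda$, and both have codimension $b$. ∎

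Let $S_j(x)$ be the fibre of the first projection $\overline O_j\to X$ over $x$. It is irreducible of dimension $d-1$ and contains $x$. Let $Q_j\supset P$ be the reduced stabilizer of $S_j(o)$, and write $F_j=F_{Q_j}$. Then
$$F_j(x)=\{x'\colon S_j(x')=S_j(x)\}\subset S_j(x).$$

For $(x_1,x_2)\in O_j$, let $Z(x_1,x_2)$ be the orbit of $x_1$ under the reduced stabilizer of $\mathfrak a(x_1,x_2)$ in $G$. It is smooth and locally closed in $X$. Put
$$K_j(x_1)=\bigcap_{x_2\colon (x_1,x_2)\in O_j}T_{x_1}Z(x_1,x_2)\subset T_{x_1}X.$$

**Lemma 2.3.** *If $Q_j=P$, then $K_j(x)=0$ for all $x$.*

*Proof.* By equivariance, take $x=o$. Write $S_j(o)=\overline{Bwo}$ with $w$ in the Weyl group, so that $(o,wo)\in O_j$. Set $\mathfrak a=\mathfrak a(o,wo)$ and $Z=Z(o,wo)$. Both are $T$-stable, and $\mathfrak g_z\subset\mathfrak a$ for every $z\in\overline Z$.

Let $\alpha\in\Delta\setminus I$. If $U_{-\alpha}$ fixed $wo$, then $\overline{Bwo}$ would be stable under the parabolic subgroup $\overline{BU_{-\alpha}}$, contrary to $Q_j=P$. Hence
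$$\mathfrak g_{-\alpha}\not\subset\mathfrak a\quad\text{for all }\alpha\in\Delta\setminus I.\tag{3}$$

Suppose that $K_j(o)\neq0$. It is a $P$-submodule of $T_oX$. Choose a weight $-\gamma$ of it, with $\gamma$ a positive root of least height. The weights are stable under the reflections $s_\beta$ with $\beta\in I$, so $(\gamma,\beta)\leq0$ for these $\beta$. Since $(\gamma,\gamma)>0$, there is $\alpha\in\Delta\setminus I$ with $(\gamma,\alpha)>0$.

Near $o$, the fixed locus in $X$ of the torus $(\ker\gamma)^0_{\rm red}$ is the curve $U_{-\gamma}o$. Its fixed locus in $Z$ is smooth, and has nonzero tangent space at $o$ because $-\gamma$ is a weight of $T_oZ$. So $\overline Z$ contains this curve, and hence its limit point $s_\gamma o$.

The root $s_\gamma(-\alpha)=\langle\alpha,\gamma^\vee\rangle\gamma-\alpha$ has nonnegative height, so it is positive. Therefore $\mathfrak g_{-\alpha}\subset\mathfrak g_{s_\gamma o}\subset\mathfrak a$, which contradicts (3). ∎

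**Lemma 2.4.** *There is an index $j$ with $Q_j\neq P$.*

*Proof.* Let $R_0$ be a component of $R$. Its image in $Y$ is ample, so it meets every member of $\mathcal M$. Hence, for some $j$, the preimage of $R_0$ in $\mathcal U_j$ has a component $D$ dominating $\mathcal M_j$.

The divisor $D\times_{\mathcal M_j}\mathcal U_j$ of $\mathcal V_j$ maps to $\overline O_j\cap(R_0\times X)$, which is irreducible of the same dimension. By (2), this map is dominant. So a general pair $(x_0,x)\in O_j\cap(R_0\times X)$ comes from two points $c_0,c$ of a general member $C'$ of $\mathcal M_j$.

If $z$ is the image of a point of $C'$ near $c_0$, then $(z,x)\in O_j$. Write $(z,x)=g(x_0,x)$. By Lemma 2.2, $g$ stabilizes $\mathfrak a(x_0,x)$, so $z\in Z(x_0,x)$. Since $C'$ is reduced, a neighbourhood of $c_0$ maps into $Z(x_0,x)$ as a scheme.

On the other hand, $C'$ is open in $C\times_YX$. So the image of its Zariski tangent space at $c_0$ contains $\ker df_{x_0}$. Hence
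$$0\neq\ker df_{x_0}\subset T_{x_0}Z(x_0,x).$$
For a fixed general $x_0$, this holds for general $x$ with $(x_0,x)\in O_j$. It then holds for all such $x$, because the spaces on the right form an equivariant vector bundle on $O_j$. Thus $K_j(x_0)\neq0$, and Lemma 2.3 gives $Q_j\neq P$. ∎

Let $\Lambda\subset Y\times Y$ be the closure of the image of $\mathcal V$. Its general fibre $\Lambda_y$ might be reducible, so the fibrations $F_j$ might define only a multivalued fibration on $Y$. We exclude this by examining where its branches come together, in the spirit of [HM2].

Let $\widehat Y$ be the normalization of $Y$ in the algebraic closure of $k(Y)$ in $k(\Lambda)$, taken for the first projection. The map $\widehat Y\to Y$ is separable, since $\mathcal V\to Y$ is smooth. A general point of $\widehat Y$ is a pair $(y,\Sigma)$, with $\Sigma$ an irreducible component of $\Lambda_y$.

The fields $k(\mathcal U)$ and $k(X)$ are algebraically closed in $k(\mathcal V)$ and $k(O_j)$ respectively. So the dominant maps $\mathcal V\to\Lambda$ and $O_j\to\Lambda$ induce rational maps over $Y$, which are morphisms by normality:
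$$e\colon\mathcal U\to\widehat Y,\qquad h_j\colon X\to\widehat Y.$$
They agree after pull-back to $\mathcal U_j$. For general $x$ we have $h_j(x)=(f(x),f(S_j(x)))$. As $j$ varies, these points exhaust the fibre over $f(x)$, since every member through $f(x)$ has a lift through $x$.

Finally, $\widehat Y\to Y$ is étale along $e(\mathcal U)$. Indeed, the smooth map $\mathcal U\to Y$ has étale-local sections through all its points, and $\widehat Y$ is normal.

**Lemma 2.5.** *For every $j$, the subgroup $Q_j$ descends along $h_j$, and $F_j(x)=S_j(x)$. For general $x$, the image $h_j(F_j(x))$ lies in $e(\mathcal U)$.*

*Proof.* The map $\psi(y,\Sigma)=\Sigma$ satisfies Lemma 1.2(c) for $h_j$ and $Q_j$, because only finitely many subvarieties of $X$ map onto a given $\Sigma$. So $Q_j$ descends. Moreover $\dim F_j$ equals the dimension of the fibres of $\psi$. It is therefore independent of $j$, and positive by Lemma 2.4.

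Let $x$ be general and $y=f(x)$. A component of the fibre of $\mathcal U_j\to X$ over $x$ is identified with some $\mathcal M_y$. The corresponding curves $C'$ sweep out a closed subset of $S_j(x)$ of dimension $d-1$, hence all of it. Thus $h_j(S_j(x))$ is the image of $\mathcal U_y\to\mathcal U\to\widehat Y$.

This last map contracts $\sigma$, and any two line bundles on $\mathcal U_y$ which are trivial on $\sigma$ are numerically proportional. So all curves in $h_j(S_j(x))$ are numerically proportional in $\widehat Y$. The descended contraction contracts those lying in $h_j(F_j(x))$, hence all of them. Therefore $S_j(x)\subset F_j(x)$. ∎

*Proof of Theorem 2.1 for flag varieties.* We claim that distinct morphisms $h_i$ and $h_j$ cannot agree along a prime divisor $D\subset X$. Suppose they do.

The map $\widehat Y\to Y$ is not étale at any point of $h_i(D)$, since otherwise $h_i$ and $h_j$ would agree on an open set. By Lemma 2.5, $D$ then misses the general fibres $F_i(x)$ and $F_j(x)$. So $D$ is a union of fibres for both fibrations.

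We have $f(F_i(x))=f(F_j(x'))$ whenever $h_i(x)=h_j(x')$ is a general point of $\widehat Y$. By (A) and (B), this holds whenever $h_i(x)=h_j(x')$. In particular, $f(F_i(x))=f(F_j(x))$ for all $x\in D$.

Fix $x\in D$. For $x'\in F_i(x)$, the fibre $F_j(x')$ is then one of the finitely many components of $f^{-1}f(F_i(x))$. These fibres cover the irreducible variety $F_i(x)$, so $F_i(x)=F_j(x)$. Hence $Q_i=Q_j$, then $S_i=S_j$, and finally $h_i=h_j$. This proves the claim.

It follows that, outside a subset of codimension two, the fibres of $\widehat Y\to Y$ have as many points as its degree. So this map is étale in codimension one, and $\widehat Y=Y$ by Lemma 1.1.

Now $Q_j\neq P$ descends along $f$, and $Y$ has Picard rank one. Hence $Q_j=G$. Then $O_j$ is open, so $b=0$ by Lemma 2.2. Proposition 1.4 gives $Y\simeq\mathbf P^n$. ∎

### 2.2. The exotic variety of type $G_2$

Let $p=2$ and let $G$ be of type $G_2$, with short simple root $\alpha_1$ and long simple root $\alpha_2$. The fundamental weights are $\varpi_1=2\alpha_1+\alpha_2$ and $\varpi_2=3\alpha_1+2\alpha_2$. Let $P^{\alpha_i}$ be the maximal reduced parabolic subgroup not containing $U_{-\alpha_i}$.

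By [Mac1, Section 2.6], $P_{\mathfrak l}$ is the product of $P^{\alpha_1}$ with the Frobenius kernels of $U_{-\alpha_1}$ and $U_{-\alpha_1-\alpha_2}$. Let $X=G/P_{\mathfrak l}$. The vector fields coming from $\mathfrak g$ span a subbundle $\mathcal F$, which gives an exact sequence
$$0\longrightarrow\mathcal F\longrightarrow T_X\longrightarrow\mathcal N\longrightarrow0.$$
The weights at $o$ are read off from the five curves $U_{-\gamma}o$:
$$\mathcal F_o\colon\ -2\alpha_1-\alpha_2,\ \ -3\alpha_1-\alpha_2,\ \ -3\alpha_1-2\alpha_2;\qquad\mathcal N_o\colon\ -2\alpha_1,\ \ -2\alpha_1-2\alpha_2.$$

We call *lines* the translates of the smooth rational curve $\ell=P^{\alpha_2}o$. They are parametrized by the fivefold $G/P^{\alpha_2}$, and a one-dimensional family passes through each point. The tangent weight of $\ell$ at $o$ is $-2\alpha_1$, so lines are nowhere tangent to $\mathcal F$.

We identify weights with divisor classes on $G/B$, dominant weights being nef. The class $H=\det\mathcal N$ pulls back to $2\varpi_1$. As $P^{\alpha_2}/B\to\ell$ has degree two, $H\cdot\ell=1$. So $H$ generates $\operatorname{Pic}X$, and summing the weights gives $-K_X=3H$.

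**Lemma 2.6.** *Let $\Gamma\to X$ be a nonconstant morphism from a smooth projective curve.*

*(a) If $\mathcal N|_\Gamma\to\mathcal A$ is a nonzero map to a line bundle, then $\deg\mathcal A\geq-H\cdot\Gamma$, with equality only if $\Gamma$ maps onto a line. Lines are not free.*

*(b) If there is a nonzero map $\mathcal F|_\Gamma\to\mathcal O_\Gamma$, then $\Gamma$ maps onto a line.*

*(c) If $D$ is a projective variety and $D\to X$ has image of dimension at least three, then every map $\mathcal N|_D\to\mathcal O_D$ is zero.*

*Proof.* Let $\mathbb P\to X$ be the bundle of rank one quotients of $\mathcal N$, with tautological class $\zeta$. The quotient of $\mathcal N_o$ of weight $-2\alpha_1-2\alpha_2$ is fixed by $B$ and moved by $s_{\alpha_2}$. It gives a finite surjection $G/B\to\mathbb P$. Under this map, $\zeta$ pulls back to $2(\varpi_2-\varpi_1)$, and $\zeta+H$ pulls back to $2\varpi_2$.

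(a) The image of the given map defines a lift $\Gamma\to\mathbb P$ with $\zeta\cdot\Gamma\leq\deg\mathcal A$. The class $\zeta+H$ is nef, and vanishes exactly on the images of the fibres of $G/B\to G/P^{\alpha_2}$. These curves map onto the lines, and $\zeta$ is negative on them. Both assertions follow.

(b) The map gives a nonzero linear form $\xi$ on $\mathfrak g$ which vanishes on $\mathfrak g_x$ for all $x$ in the image of $\Gamma$. After a translation, this image contains $o$ and some $wo\neq o$.

The weights of $\mathfrak g/\mathfrak g_{wo}$ are the short root $-w\varpi_1$ and the two long roots adjacent to it. One of them must be a weight of $\mathfrak g/\mathfrak g_o$, so $w\varpi_1$ and $\varpi_1$ make an angle $\pi/3$. Applying $s_{\alpha_2}$ if necessary, we may take $w=s_{\alpha_1}$. The only common weight is then the lowest root, so $\xi$ is a $B$-eigenvector.

The closed set $\{x\colon\xi(\mathfrak g_x)=0\}$ is thus $B$-stable. Its only $T$-fixed points are $o$ and $s_{\alpha_1}o$, so it equals $\ell$.

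(c) Suppose there is a nonzero map. After replacing $D$ by a generically finite cover, we may assume that its image is $\mathcal O(-D')$ for an effective Cartier divisor $D'$, and that the resulting map $D\to\mathbb P$ lifts to $G/B$. Then $2(\varpi_2-\varpi_1)\equiv-D'$ on $D$.

The sum of the squares of the short positive roots $2\varpi_1-\varpi_2$, $\varpi_2-\varpi_1$ and $\varpi_1$ is invariant under the Weyl group. So it vanishes in the rational Chow ring of $G/B$, which gives
$$\varpi_2^2=3\varpi_1(\varpi_2-\varpi_1).$$
For $A$ ample on $D$, we obtain $\varpi_2^2\cdot A^{\dim D-2}\leq0$. Hence the image of $D$ in $G/P^{\alpha_2}$ has dimension at most one. Its image in $X$ then has dimension at most two, a contradiction. ∎

*Proof of Theorem 2.1 for $G_2/P_{\mathfrak l}$.* Write $R\sim rH$ with $r\geq1$, so that $-f^*K_Y=(3+r)H$. The images of lines cover $Y$, hence $d\leq3+r$.

**Step 1: splitting types.** Let $C$ be a rational curve of degree $d$ meeting $Y^\circ$. Let $\Gamma$ be the normalization of a component of $C\times_YX$, of degree $m$ over $C$. Then
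$$H\cdot\Gamma=\frac{md}{3+r}\leq m,$$
and $T_X|_\Gamma\to T_Y|_\Gamma$ is generically an isomorphism.

Suppose that $T_Y|_C$ has a summand $\mathcal O(a)$ with $a<0$. The globally generated bundle $\mathcal F|_\Gamma$ maps to zero in its pull-back, so $\mathcal N|_\Gamma$ maps to it nontrivially. Lemma 2.6(a) gives $ma\geq-H\cdot\Gamma\geq-m$. Hence $a=-1$, $d=3+r$, and $\Gamma$ maps onto a line. In particular (1) holds, and $\dim\mathcal M=d+2$.

Call $C$ *ordinary* if $T_Y|_C\simeq E\oplus\mathcal O^b$ with $E$ ample and $b\leq1$. Suppose that $\Gamma$ does not map onto a line. Then $C$ is free, say $T_Y|_C\simeq E\oplus\mathcal O^b$ with $E$ ample, and $\mathcal F|_\Gamma\to\mathcal O^b$ vanishes by Lemma 2.6(b). So $\mathcal N|_\Gamma\to\mathcal O^b$ is generically surjective. Since $\mathcal N|_\Gamma$ has rank two and positive degree, $b\leq1$. Thus, *if $C$ is not ordinary, every such $\Gamma$ maps onto a line.*

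**Step 2: the general member is not the image of a line.** Otherwise $d+2\leq5$, so $d<3+r$, and all members are free by Step 1. The families $\mathcal M_j$ are then defined. In one of them, the general member $C'$ maps birationally, hence isomorphically, onto a line.

The curve $C'$ has trivial normal bundle in $\mathcal U_j$, so $T_{\mathcal U_j}|_{C'}$ is globally generated. Since $\mathcal U_j\to X$ is smooth, the line is free. This contradicts Lemma 2.6(a).

So the general member is ordinary. If it has $b=0$, then $Y\simeq\mathbf P^5$ by Proposition 1.4. Assume from now on that $b=1$; then no member is very free. The ample part $E$ has rank four and receives a nonzero map from $T_C=\mathcal O(2)$, so $d\geq5$.

**Step 3: a morphism to $\mathbf P^1$.** Fix a general $y$ and a point $x\in f^{-1}(y)$, and identify $T_xX$ with $T_yY$. We have $\dim\mathcal M_y\geq3$. The images of lines form a subset of $\mathcal M_y$ of dimension at most one. By Step 1, it contains the closed set $\Sigma$ of non-ordinary members.

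Over $\mathcal M_y\setminus\Sigma$, the number $h^0(\Omega_Y|_C)$ is constantly one. So the ample parts form a subbundle $\mathcal E\subset T_Y|_{\mathcal U_y}$ there, whose quotient is a line bundle pulled back from the base. Along $\sigma$, this gives hyperplanes $E_C\subset T_xX$. They contain $\mathcal F_x$ for general $C$, by Step 1, and hence for all $C\notin\Sigma$. We obtain a morphism
$$\gamma\colon\mathcal M_y\setminus\Sigma\longrightarrow\mathbf P(\mathcal N_x)=\mathbf P^1,\qquad C\longmapsto E_C/\mathcal F_x.$$

This morphism extends to $\mathcal M_y$. Indeed, if $C\in\Sigma$, then its lift through $x$ at the marked point is a line. So $C$ is immersed at that point, with tangent direction outside $\mathcal F_x$. Near $C$, projecting the tangent direction to $\mathcal N_x$ therefore defines a morphism to $\mathbf P^1$. It agrees with $\gamma$ off $\Sigma$, since the tangent direction lies in the ample part.

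**Step 4: conclusion.** There is a closed subvariety $W\subset\mathcal M_y$ of dimension at least two, on which $\gamma$ is constant, and in which $W\cap\Sigma$ has codimension at least two. Take $\mathcal M_y$ itself if $\gamma$ is constant, and a component of a general fibre otherwise. Replace $W$ by its normalization, and let $\mathcal U_W$ be the induced $\mathbf P^1$-bundle.

Away from $\Sigma$, the quotient of $T_Y|_{\mathcal U_W}$ by $\mathcal E$ is trivial along $\sigma$, hence trivial. By normality, we get a nonzero map $T_Y|_{\mathcal U_W}\to\mathcal O$ on all of $\mathcal U_W$.

Let $D$ be a reduced irreducible component of $\mathcal U_W\times_YX$. It dominates $\mathcal U_W$, so its image in $X$ has dimension at least three by bend-and-break. The induced map $T_X|_D\to\mathcal O_D$ is nonzero. It kills $\mathcal F|_D$ by Lemma 2.6(b), since the general member of $W$ is not the image of a line. This contradicts Lemma 2.6(c). ∎

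## 3. Higher Picard ranks and inseparable morphisms

In this section, $X=G/P$ is an arbitrary parabolic variety.

### 3.1. Splitting off a factor

**Proposition 3.1.** *Let $f\colon X\to Y$ be a finite morphism onto a smooth projective variety, and assume that $f$ is not purely inseparable. Then there are subgroups $Q$ and $Q^*$, both descending along $f$, such that:*

- *$X\simeq X_Q\times X_{Q^*}$;*
- *$Y_{Q^*}$ has Picard rank one;*
- *$f_{Q^*}$ is not purely inseparable.*

*Proof.* Let $X_s$ be the normalization of $Y$ in the separable closure of $k(Y)$ in $k(X)$. By Lemma 1.1, $X_s\to Y$ is non-étale along some prime divisor. At a non-étale point $x$, its henselization has degree greater than one. So $(x,x)$ lies on a non-diagonal component of $X_s\times_YX_s$.

The map $X\to X_s$ is a universal homeomorphism. We thus obtain a prime divisor $D\subset X$ and a non-diagonal irreducible component $Z$ of $X\times_YX$ containing $(x,x)$ for all $x\in D$. By (A), $Z$ has dimension $n$.

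Choose an extremal ray of $Y$ on which the divisor $f(D)$ is positive, and let $Q$ be the subgroup attached to it by Lemma 1.3(ii). Let $Q^*$ be generated by $P_{\rm red}$ and the subgroups attached to the other extremal rays. Then $Q^*$ descends and $Q\cap Q^*=P_{\rm red}$. The subgroup generated by $Q$ and $Q^*$ also descends, and its contraction kills every extremal ray of $Y$. So this subgroup is $G$. The variety $Y_{Q^*}$ has Picard rank one, since its cone of curves is generated by the image of the chosen ray.

**Step 1.** The divisor $f(D)$ meets every fibre of $\phi_Q$, so $D$ dominates $X_Q$. The image of $Z$ in $X_Q\times_{Y_Q}X_Q$ is therefore irreducible and contains the diagonal. By dimension, it equals the diagonal:
$$\pi_Q(x)=\pi_Q(x')\quad\text{for all }(x,x')\in Z.\tag{4}$$

**Step 2.** Write $F^*=F_{Q^*}$. The image of $Z$ in $X_{Q^*}\times_{Y_{Q^*}}X_{Q^*}$ has dimension at most $\dim X_{Q^*}$. Hence, for $(x,x')\in Z$, the set $Z\cap(F^*(x)\times F^*(x'))$ has dimension at least $\dim F^*(x)$. It is finite over both factors, so it surjects onto both. By (4),
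$$\pi_Q(F^*(x))=\pi_Q(F^*(x'))\quad\text{for all }(x,x')\in Z.\tag{5}$$

**Step 3.** Let $Q'$ be the reduced stabilizer of $\pi_Q(F^*(o))$ in $Q$. The fibres of $\pi_{Q'}$ are those of the map
$$x\longmapsto\big(\pi_Q(x),\ \pi_Q(F^*(x))\big).$$
Since $Z$ is not the diagonal, (4) and (5) show that $Q'\neq P_{\rm red}$.

As $Q^*$ descends, we may define a map of sets on $Y$ by
$$\psi(f(x))=\big(\phi_Q(f(x)),\ \phi_Q(f(F^*(x)))\big).$$
Since $f_Q$ is finite, the fibres of $\psi f$ are finite unions of fibres of $\pi_{Q'}$. By Lemma 1.2, $Q'$ descends. Its contraction on $Y$ kills one curve of the chosen ray, hence all of them. Therefore $Q'=Q$.

This says that $QQ^*Q=Q^*Q$. So the set $Q^*Q$ is stable under left multiplication by both $Q$ and $Q^*$, and it equals $G$. The product decomposition follows from (X3). Finally, by (4), a non-diagonal point of $Z$ gives two distinct points of $X_{Q^*}$ with the same image in $Y_{Q^*}$. ∎

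*Proof of Proposition 3.* Suppose that $f$ is not purely inseparable, and apply Proposition 3.1. Since $G$ is simple, the proof of (X3) shows that $Q=G$ or $Q^*=G$. The second case is excluded because $Y_{Q^*}$ is not a point. So $Q^*=P_{\rm red}$, and $Y=Y_{Q^*}$ has Picard rank one. ∎

### 3.2. Separable morphisms

*Proof of Theorem 2.* We argue by induction on $\dim X$. If $\deg f=1$, take $s=0$. Otherwise, apply Proposition 3.1. By Lemma 1.3(iii), $f_Q$ and $f_{Q^*}$ are separable. Their product factors as
$$X=X_Q\times X_{Q^*}\longrightarrow Y\longrightarrow Y_Q\times Y_{Q^*}.$$
We show that the second arrow is an isomorphism.

Let $\widetilde X_1\to Y_Q$ and $\widetilde X_2\to Y_{Q^*}$ be the Galois closures of $f_Q$ and $f_{Q^*}$, with groups $\Gamma_1$ and $\Gamma_2$. Then $Y=(\widetilde X_1\times\widetilde X_2)/\Gamma$ for a subgroup $\Gamma\subset\Gamma_1\times\Gamma_2$. This subgroup surjects onto both factors, because $\phi_Q$ and $\phi_{Q^*}$ are contractions.

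Set $N_i=\Gamma\cap\Gamma_i$. The group $\Gamma/(N_1\times N_2)$ acts faithfully on each $\widetilde X_i/N_i$. So it acts freely on their product outside a subset of codimension at least two. The quotient is $Y$, hence the group is trivial by Lemma 1.1. Thus $\Gamma=\Gamma_1\times\Gamma_2$, and $Y\simeq Y_Q\times Y_{Q^*}$.

Both factors are smooth. Applying the induction hypothesis to $f_Q$ gives the decomposition of $f$. If $X_i$ is a flag variety or has Picard rank one, then $Y_i$ is a projective space by Theorem 2.1 and [Mac1, Theorem 1].

In case (1), all the $X_i$ are flag varieties by (X2). In case (2), comparing Picard ranks shows that $X_1,\dots,X_s$ have Picard rank one. Case (3) follows from Proposition 3. ∎

### 3.3. An example in Picard rank two

**Example 3.2.** Let $p>0$ and consider
$$Y=\{x_0y_0^p+x_1y_1^p+x_2(y_2^p-y_0^{p-1}y_1)=0\}\subset\mathbf P^2\times\mathbf P^2.$$
The morphism $[y_0:y_1:y_2]\mapsto[y_0^p:y_1^p:y_2^p-y_0^{p-1}y_1]$ is finite and bijective. The variety $Y$ is the pull-back along it of the flag variety $X=\{\sum x_iy_i=0\}$ of $\mathrm{SL}_3$. So $Y$ is a $\mathbf P^1$-bundle over $\mathbf P^2$, hence smooth, and $Y\to X$ is purely inseparable. An iterated Frobenius morphism of $Y$ factors through $X$, which gives a finite surjection $X\to Y$.

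However, $Y$ is not homogeneous. Its first projection is a contraction, so by Blanchard's lemma a transitive action of a connected group would make all its fibres isomorphic. But the fibre over $[1:0:0]$ is nonreduced, while the fibre over $[0:0:1]$ is reduced.

Thus separability cannot be dropped from any of the three cases of Theorem 2, in any positive characteristic.

**Problem.** Let $f\colon X\to Y$ be a finite morphism from a parabolic variety onto a smooth projective variety of Picard rank one. Must $Y$ be a flag variety or $G_2/P_{\mathfrak l}$? We have neither a proof nor a counterexample when $f$ is inseparable, or when $X$ has Picard rank at least two and is not a flag variety. By Theorem 2, the second case is the only remaining obstacle to the homogeneity of all smooth separable images of parabolic varieties.
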